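\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[totalwidth=14cm,totalheight=20cm]{geometry}

\newtheorem{defi}{Definition}[section]
\newtheorem{teo}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{oss}[defi]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GH}{\mathcal{GH}}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\II}{\mathrm{I\!I}}

\title[Exotic Anti-de Sitter $4$-manifolds]{Anti-de Sitter $4$-manifolds that do not deform\\ to Fuchsian ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

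\begin{abstract}
We prove that the space of globally hyperbolic maximal Anti-de Sitter structures on $M\times\R$, with $M$ a closed hyperbolic $3$-manifold, can have arbitrarily many connected components. In particular, some of these spacetimes cannot be deformed to a Fuchsian one, even in a finite cover. They can be chosen to contain a Cauchy hypersurface with arbitrarily small principal curvatures. This gives a negative answer, in dimension $3+1$, to a question in \cite{BBD}. It follows that the pairs of metrics that can be prescribed on the boundary of a convex Anti-de Sitter $4$-manifold may form a disconnected set. The same construction applies to quasi-Fuchsian hyperbolic $4$-manifolds.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Anti-de Sitter (AdS) geometry is Lorentzian geometry of constant curvature $-1$. The role of quasi-Fuchsian manifolds is played in it by the globally hyperbolic, maximal, Cauchy compact (GHMC) spacetimes. In dimension $2+1$, Mess (\cite{Mess}) parameterised those with a Cauchy surface $S$ of genus at least $2$ by two copies of the Teichm\"uller space of $S$. In particular each of them can be deformed to a Fuchsian one, that is, to one with a totally geodesic Cauchy surface.

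Deformation from the Fuchsian case is the basic method for prescribing boundary data. Tamburelli (\cite{Tam}) used it to show that any two metrics of curvature less than $-1$ on $S$ are induced on the boundary of a convex AdS $3$-manifold. Prosanov, Schlenker and Smith (\cite{PSS}) recently proved that this manifold is unique, which completes the answer to Question 3.5 of \cite{BBD}.

The first question in higher dimension is whether the starting point of this method survives: \emph{is every GHMC AdS spacetime with Gromov hyperbolic fundamental group a deformation of a Fuchsian one?} See \cite{BM} and Section 5 of \cite{BBD}. Barbot (\cite{Bar}) proved that the holonomies of these spacetimes fill whole components of the representation variety, so the question is whether there are components other than the Fuchsian one. Flat spacetimes with hyperbolic Cauchy hypersurfaces are parameterised by a vector space (\cite{Bon}), so nothing of this kind happens for them. In dimension $n+1\geq5$, Lee and Marquis (\cite{LM}, for $n\leq8$) and Monclair, Schlenker and Tholozan (\cite{MST}) built AdS spacetimes whose Cauchy hypersurfaces carry no hyperbolic metric, so that there is no Fuchsian spacetime to deform to. Lee and Marquis also found Coxeter groups with disconnected deformation spaces. In dimension $3+1$ the Cauchy hypersurface is always hyperbolisable, and the examples of \cite{MST} do deform to Fuchsian ones. To our knowledge, the question was open in dimension $3+1$, and no counterexample with hyperbolic Cauchy hypersurface was known in any dimension.

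We answer it in the negative. Let $\GH(M)$ be the deformation space of GHMC AdS structures on $M\times\R$.

\medskip
\noindent{\bf Theorem \ref{main}} {\it For every $N\geq2$ there is a cusped hyperbolic $3$-manifold $Y$ with the following property. For every $\epsilon>0$, infinitely many closed hyperbolic Dehn fillings $M$ of $Y$ admit spacetimes $X_1,\dots,X_N\in\GH(M)$ such that:
\begin{enumerate}[(i)]
\item each $X_i$ has a Cauchy hypersurface with principal curvatures in $(-\epsilon,\epsilon)$;
\item for every finite cover $\hat M$ of $M$, the lifts of the $X_i$ lie in $N$ distinct connected components of $\GH(\hat M)$;
\item for every $d\geq5$, the holonomies of the $X_i$ lie in $N$ distinct connected components of $\Hom(\pi_1M,GL(d,\C))$.
\end{enumerate}}

\medskip
\noindent{\bf Corollary \ref{exotic}} {\it There are GHMC AdS $4$-manifolds with hyperbolisable Cauchy hypersurface of which no finite cover can be deformed to a Fuchsian spacetime.}

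\medskip
By (i), no bound on the extrinsic curvature forces a spacetime into the Fuchsian component. By (iii), the components stay distinct in $SO(3,q+1)$ for all $q\geq1$, so the higher-dimensional Teichm\"uller spaces of Beyrer and Kassel (\cite{BK}) are disconnected for these lattices too. For the prescription of boundary metrics we obtain:

\medskip
\noindent{\bf Corollary \ref{boundary}} {\it If $g_+$ and $g_-$ are induced on the boundary of a compact convex AdS manifold $M\times[0,1]$, then they have the same $\eta$-invariant. For the manifolds $M$ of Theorem \ref{main}, the set of such pairs $(g_+,g_-)$ has at least $N$ connected components.}

\medskip
The proof also works in hyperbolic space:

\medskip
\noindent{\bf Theorem \ref{hyperbolic}} {\it For every $N\geq2$ and $\epsilon>0$ there are a closed hyperbolic $3$-manifold $M$ and $N$ convex cocompact hyperbolic metrics on $M\times\R$, for each of which $M\times\{0\}$ has principal curvatures in $(-\epsilon,\epsilon)$, whose holonomies lie in distinct connected components of $\Hom(\pi_1M,SO_0(4,1))$.}

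\medskip
The proof has three steps. The first provides an invariant: the $\eta$-invariant of the induced metric is the same for all Cauchy hypersurfaces of a spacetime, and it is locally constant on $\GH(M)$.

The second step produces spacetimes. We consider hyperbolic orbifolds bounded by two totally geodesic walls that meet along a closed geodesic of length $\ell$. We call them wedges. The walls are determined by $\ell$, so different wedges can be glued cyclically around their common edge. The holonomy around the edge is then a screw motion, with rotation angle $A(\ell)$ and translation length $s(\ell)$. When $s(\ell)=0$ we get a cone metric, and when moreover $A(\ell)$ is slightly larger than $2\pi$ we can fold it along the walls into $AdS_4$. The $\eta$-invariant of the resulting spacetime is, up to constants, the value at $\ell$ of a primitive of $s$. So the spacetimes correspond to critical points of a function of one variable, and their invariants to its critical values.

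The third step shows that this function can have many critical values. We obtain wedges from Dehn fillings of the Borromean rings, and compute that their contributions span a large space of rational functions. Interpolation then concludes the proof.

Several ingredients come from earlier work. Folding cone-manifolds along walls goes back to Gromov and Thurston (\cite{GT}), and in AdS geometry it is due to \cite{MST}. The use of Chern--Simons invariants as obstructions to immersions, and their rigidity for flat connections, are classical (\cite{CS}). Proposition \ref{variation} is a case of the variation formulas of Yoshida (\cite{Yos}) and Kirk--Klassen (\cite{KK}), and the gluing of wedges is a deformation of the belted sum of Adams (\cite{Ada}). The closest result we know of was announced by Ballas, Danciger, Lee and Marquis (\cite{BDLM}), who use Dehn filling to find convex projective structures that are not deformations of the hyperbolic one. Disconnected spaces of conformally flat structures on hyperbolic $3$-manifolds were found by Apanasov (\cite{Apa}) using wildly embedded limit sets, which do not occur in Theorem \ref{hyperbolic}.

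We do not classify the components of $\GH(M)$, and the question remains open for hyperbolic manifolds $M$ of dimension at least $4$.

\subsection*{Outline of the paper} Section \ref{sec:ads} fixes the setting and states the results. The invariant is studied in Section \ref{sec:eta}. We construct the wedges in Section \ref{sec:wedges}, glue them in Section \ref{sec:gluing} and fold them in Section \ref{sec:folding}. The theorems are proved in Section \ref{sec:proof}.

\section{Anti-de Sitter space and GHMC $4$-manifolds}\label{sec:ads}

Throughout, $M$ is a closed, connected, oriented $3$-manifold. For $\kappa=\pm1$ endow $\R^5$ with the quadratic form
\[
\langle x,x\rangle=-x_0^2+x_1^2+x_2^2+x_3^2+\kappa x_4^2
\]
and let $Q_\kappa=\{\langle x,x\rangle=-1\}$. Then $Q_{-1}$ is $AdS_4$, and each component of $Q_{+1}$ is $\HH^4$.

\begin{defi}
Embedding data in $Q_\kappa$ on $M$ consist of a Riemannian metric $g$ and an operator $B:TM\to TM$ that are locally the induced metric and the shape operator of a hypersurface of $Q_\kappa$.
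\end{defi}

Let $\nabla$ be the Levi-Civita connection of $g$, and let $E=TM\oplus\R\nu\oplus\R e$, where $\nu$ and $e$ stand for the unit normal and the position vector. The Gauss and Codazzi equations say that the connection
\begin{equation}\label{flat}
D_UW=\nabla_UW-\kappa\, g(BU,W)\,\nu+g(U,W)\,e,\qquad D_U\nu=BU,\qquad D_Ue=U
\end{equation}
on $E$ is flat. Its monodromy is the \emph{holonomy} of $(g,B)$. We view it in $GL(d,\C)$, for any $d\geq5$, by adding a trivial summand.

If $\kappa=-1$, the metric
\begin{equation}\label{adsmetric}
-dt^2+g\big((\cos t\,\Id+\sin t\,B)\,\cdot\,,(\cos t\,\Id+\sin t\,B)\,\cdot\,\big)
\end{equation}
has constant curvature $-1$ on $M\times(-t_0,t_0)$, as long as it is nondegenerate. The slices are Cauchy hypersurfaces: every inextendible causal curve meets each of them once. This spacetime has a unique maximal extension with the same Cauchy hypersurfaces (\cite{CBG}; see \cite{Mess,ABBZ} for constant curvature), and the spacetimes so obtained are the GHMC ones. All Cauchy hypersurfaces below are smooth and spacelike.

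\begin{defi}
$\GH(M)$ is the space of GHMC AdS metrics on $M\times\R$ for which $M\times\{0\}$ is a Cauchy hypersurface with future $M\times(0,\infty)$, modulo isometries isotopic to the identity. It carries the quotient of the topology of smooth convergence on compact sets.
\end{defi}

A spacetime is \emph{Fuchsian} if it comes from data $(g,0)$. Then $g$ is hyperbolic, so by Mostow rigidity all Fuchsian spacetimes in $\GH(M)$ have isometric totally geodesic slices.

\begin{teo}\label{main}
For every $N\geq2$ there is a cusped hyperbolic $3$-manifold $Y$ with the following property. For every $\epsilon>0$, infinitely many closed hyperbolic Dehn fillings $M$ of $Y$ admit spacetimes $X_1,\dots,X_N\in\GH(M)$ such that:
\begin{enumerate}[(i)]
\item each $X_i$ has a Cauchy hypersurface with principal curvatures in $(-\epsilon,\epsilon)$;
\item for every finite cover $\hat M$ of $M$, the lifts of the $X_i$ lie in $N$ distinct connected components of $\GH(\hat M)$;
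\item for every $d\geq5$, the holonomies of the $X_i$ lie in $N$ distinct connected components of $\Hom(\pi_1M,GL(d,\C))$.
\end{enumerate}
\end{teo}

\begin{cor}\label{exotic}
There are GHMC AdS $4$-manifolds with hyperbolisable Cauchy hypersurface of which no finite cover can be deformed to a Fuchsian spacetime.
\end{cor}

By a \emph{compact convex AdS manifold} we mean a convex domain of a GHMC spacetime bounded by two strictly convex Cauchy hypersurfaces.

\begin{cor}\label{boundary}
If $g_+$ and $g_-$ are induced on the boundary of a compact convex AdS manifold $M\times[0,1]$, then they have the same $\eta$-invariant. For the manifolds $M$ of Theorem \ref{main}, the set of such pairs $(g_+,g_-)$ has at least $N$ connected components.
\end{cor}

\begin{teo}\label{hyperbolic}
For every $N\geq2$ and $\epsilon>0$ there are a closed hyperbolic $3$-manifold $M$ and $N$ convex cocompact hyperbolic metrics on $M\times\R$, for each of which $M\times\{0\}$ has principal curvatures in $(-\epsilon,\epsilon)$, whose holonomies lie in distinct connected components of $\Hom(\pi_1M,SO_0(4,1))$.
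\end{teo}

\section{The $\eta$-invariant of a Cauchy hypersurface}\label{sec:eta}

Let $\nabla_t$, $t\in[0,1]$, be a path of connections on a vector bundle over $M$, with curvatures $R_t$. It defines a connection over $[0,1]\times M$ with curvature $\mathbf R=dt\wedge\dot\nabla_t+R_t$. Set
\begin{equation}\label{defcs}
\cs(\nabla_0,\nabla_1)=-\frac1{8\pi^2}\int_{[0,1]\times M}\tr(\mathbf R\wedge\mathbf R)=-\frac1{4\pi^2}\int_0^1dt\int_M\tr(\dot\nabla_t\wedge R_t)\ .
\end{equation}
By Chern--Weil theory this number depends only on the endpoints. It is additive under concatenation and under direct sums, and it is multiplied by the degree when we pass to a finite cover. If $\nabla_0$ and $\nabla_1$ are gauge equivalent, it is the characteristic number $\frac12c_1^2-c_2$ of a bundle over $S^1\times M$, so it lies in $\frac12\Z$.

For two metrics $g_0,g_1$ we write $\cs(g_0,g_1)$ for the value on their Levi-Civita connections. The Atiyah--Patodi--Singer signature theorem (\cite{APS}), applied to $[0,1]\times M$, gives
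\[
\cs(g_0,g_1)=3\big(\eta(g_1)-\eta(g_0)\big)
\]
with the appropriate sign convention. Here $\eta(g)\in\R$ is the $\eta$-invariant of the signature operator, which depends only on the oriented isometry class of $g$.

\begin{lemma}\label{vanish}
Let $g_t$ be a path of metrics. The form $\tr(\dot\nabla_t\wedge R_t)$ vanishes at a point $p$ in each of the following cases:
\begin{enumerate}[(a)]
\item every $g_t$ is hyperbolic near $p$;
\item an orientation-reversing local diffeomorphism fixes $p$ and preserves every $g_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (a), $\tr(\dot\nabla_W\circ R(U,V))=g_t(U,\dot\nabla_WV)-g_t(V,\dot\nabla_WU)$. The cyclic sum over $U,V,W$ vanishes, because the connections are torsion-free and so $\dot\nabla$ is symmetric. In case (b) the $3$-form is invariant under the diffeomorphism, hence equal to its opposite at $p$.
\end{proof}

\begin{prop}\label{rigid}
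Let $(g_0,B_0)$ and $(g_1,B_1)$ be embedding data on $M$. If their holonomies lie in the same component of $\Hom(\pi_1M,GL(d,\C))$ for some $d\geq 5$, then $\cs(g_0,g_1)\in\frac12\Z$.
\end{prop}
\begin{proof}
Write the connection (\ref{flat}) as $D=\hat\nabla+a$, where $\hat\nabla$ is the sum of $\nabla$ and of the trivial connection on $\R\nu\oplus\R e$. The $1$-form $a$ is off-diagonal for the splitting $TM\oplus(\R\nu\oplus\R e)$. The off-diagonal part of the curvature of $D$ is $d^{\hat\nabla}a$, which therefore vanishes. So the curvature of $\hat\nabla+ta$ is block diagonal for all $t$, and its product with $a$ has zero trace. Thus $\cs(\hat\nabla,D)=0$, and
\[
\cs(g_0,g_1)=\cs(D_0,D_1)\ .
\]
Two points in the same component of an algebraic set are joined by a piecewise smooth arc. Such an arc of representations gives a path of flat connections on $(E\otimes\C)\oplus\C^{d-5}$, from $D_0$ to a connection gauge equivalent to $D_1$. This path contributes nothing to (\ref{defcs}), and the gauge equivalence contributes an element of $\frac12\Z$.
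\end{proof}

\begin{prop}\label{locconst}
The $\eta$-invariants of the metrics occurring in embedding data on $M$ form a discrete subset of $\R$. All Cauchy hypersurfaces of a spacetime $X\in\GH(M)$ have the same $\eta$-invariant $\eta(X)$, and $\eta$ is locally constant on $\GH(M)$.
\end{prop}
\begin{proof}
The algebraic set $\Hom(\pi_1M,GL(5,\C))$ has finitely many components. By Proposition \ref{rigid}, the values of $3\eta$ lie in finitely many cosets of $\frac12\Z$.

Let $S_0,S_1$ be Cauchy hypersurfaces of $X$. By \cite{BS}, each $S_j$ is the zero set of a smooth function $\tau_j$ with past-directed timelike gradient. The same property holds for the gradient of $(1-t)\tau_0+t\tau_1$. Its zero set lies in $\{\tau_0\tau_1\leq0\}$, which is compact by global hyperbolicity. These zero sets therefore form an isotopy from $S_0$ to $S_1$ through compact spacelike hypersurfaces. Along it $\eta$ is continuous with discrete values, hence constant.

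Finally, the metric induced on $M\times\{0\}$ depends continuously on the spacetime metric. So $\eta$ is continuous on $\GH(M)$, hence locally constant.
\end{proof}

\section{Hyperbolic wedges}\label{sec:wedges}

Realise the Borromean rings in $S^3=\R^3\cup\{\infty\}$ as the ellipses
\begin{gather*}
L=\{x_3=0,\ \tfrac14x_1^2+x_2^2=1\},\qquad K=\{x_2=0,\ \tfrac14x_3^2+x_1^2=1\},\\
C=\{x_1=0,\ \tfrac14x_2^2+x_3^2=1\}\ .
\end{gather*}
The flat disc $F$ bounded by $L$ meets $K$ twice and misses $C$. All linking numbers are zero. For each component $J$ let $\mu_J,\lambda_J$ be the meridian and longitude, oriented coherently. The complement of the link is hyperbolic, and we use the following form of the Dehn filling theorem.

\begin{teo}[\cite{Thu}, \cite{NZ}; see also Appendix B of \cite{BP}]\label{NZ}
The deformations of the complete structure form a smooth family, parameterised by $u=(u_L,u_K,u_C)$ in a neighbourhood $\mathcal U$ of $0\in\C^3$, with the following properties.
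\begin{enumerate}[(i)]
\item The complex lengths of $\mu_J$ and $\lambda_J$ are $u_J$ and $v_J=u_J\tau_J(u)$. The function $\tau_J$ is holomorphic and even in each variable, and $\tau_J(0)$ is the cusp shape.
\item The $1$-form $\sum_Jv_J\,du_J$ is closed.
\item If $u_J=0$, the end at $J$ is a cusp. Otherwise it is foliated by flat tori equidistant from the axis of its holonomy.
\item If $au_J+bv_J=2\pi\ii$ with $a,b\in\Z$, the completion of this end is the Dehn filling along $(a,b)$, with cone angle $2\pi/\gcd(a,b)$.
\end{enumerate}
\end{teo}

\begin{lemma}\label{lambert}
Let $\alpha,\beta\geq0$ be small and $u=(\ii\alpha,\ii\beta,0)$. Then $F$ is totally geodesic, $v_L$ is real and, for a suitable orientation convention,
\[
\frac1{\tau_C}=\frac\ii2\sqrt{1+\tan^2\tfrac\alpha2+\tan^2\tfrac\beta2}\ .
\]
\end{lemma}
\begin{proof}
The coordinate planes cut $S^3$ into eight octants. Each ellipse $J$ divides one side of an octant into an inner face $J^i$ and an outer face $J^o$, and this makes the octant a cube. We realise it as a Lambert cube in the upper half-space, with the edge $C^i\cap C^o$ collapsed to $\infty$.

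Let $w^2=1+\tan^2\frac\alpha2+\tan^2\frac\beta2$ and consider the rectangle $[0,w]\times[0,1]$. The faces $C^i,C^o$ are the vertical planes over its left and right sides, and $K^i,L^o$ those over its bottom and top sides. The face $L^i$ is the hemisphere of radius $1/\cos\frac\alpha2$ centred at $(0,0)$, and $K^o$ is the hemisphere of radius $1/\cos\frac\beta2$ centred at $(w,1)$. The squares of these radii add up to $w^2+1$, so the hemispheres are orthogonal. The dihedral angles at $L^i\cap L^o$ and $K^i\cap K^o$ are $\alpha/2$ and $\beta/2$, and all the others are right.

Eight copies of the cube give a structure with cone angles $\alpha$ along $L$ and $\beta$ along $K$, and with a cusp at $C$. It tends to the complete structure as $\alpha,\beta\to0$, so it is the structure with parameter $u$. The disc $F$ is made of four copies of $L^i$ and is totally geodesic. Hence $\lambda_L$ has no rotational part. On the cusp torus at $C$, the meridian and the longitude are orthogonal, of lengths $2w$ and $4$.
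\end{proof}

By the cyclic symmetry of the link, $1/\tau_J(0)=\ii/2$ for each $J$. The next lemma shows that $F$ remains totally geodesic under deformations that break the reflection symmetries.

\begin{lemma}\label{wall}
Let $\mathcal U$ be small enough. Suppose that $u_K=2\pi\ii/m$ with $m\geq3$ an integer, and that $v_L=\ell$ is real and positive. Write $u_L=s+\ii\alpha$, and complete the end at $K$. Then, after an isotopy, $F$ is a totally geodesic suborbifold, disjoint from the end at $C$. The end at $L$ has coordinates $(r,x,y)\in(0,r_0)\times(\R/\Z)^2$ in which $F=\{x=0\}$, the $x$- and $y$-circles are $\mu_L$ and $\lambda_L$, and the metric is
\begin{equation}\label{tube}
dr^2+\sinh^2r\;\alpha^2dx^2+\cosh^2r\,(\ell\,dy+s\,dx)^2\ .
\end{equation}
\end{lemma}
\begin{proof}
The group $\pi_1(F\setminus K)$ is freely generated by two meridians of $K$ whose product is $\lambda_L$. The traces of these three elements are real. Near an irreducible pair of matrices, the triple of traces is a submersion, both over $\R$ and over $\C$, and its complex fibres are the conjugacy classes. At $u=0$ the group preserves a plane. It follows that the deformed group preserves a nearby plane.

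Take a compact core of the link complement bounded by the tori of Theorem \ref{NZ}(iii). On it the developing map is $C^\infty$-close to that of the complete structure. The invariant plane therefore defines an embedded totally geodesic surface in the core, close and isotopic to $F$.

The meridians of $K$ act as rotations of order $m\geq3$ preserving the plane, so their axes are orthogonal to it. The surface thus extends into the tube around $K$ as two meridian discs. The axis of $\lambda_L$ lies in the plane, so the surface extends into the end at $L$ as a half-plane bounded by this axis. Cylindrical coordinates around the axis give (\ref{tube}).
\end{proof}

Fix once and for all a large integer $m$, and restrict to $u_K=2\pi\ii/m$. Near the origin of this slice $(v_L,v_C)$ are coordinates, and
\[
u_L=v_L\,f_L(v_L^2,v_C^2),\qquad u_C=v_C\,f_C(v_L^2,v_C^2)\ ,
\]
with $f_L,f_C$ holomorphic and close to $\ii/2$. By Theorem \ref{NZ}(ii) the form $u_L\,dv_L+u_C\,dv_C$ is closed, that is,
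\begin{equation}\label{sym}
\partial_2f_L=\partial_1f_C\ .
\end{equation}
By Lemma \ref{lambert} there is $\ell_0>0$ such that, for $0\leq\ell\leq\ell_0$,
\begin{equation}\label{xi}
\ell f_L(\ell^2,0)=\ii\alpha_\infty(\ell),\qquad f_C(\ell^2,0)=\ii\sqrt{\xi(\ell)},\qquad \xi=\tfrac14\Big(1+\tan^2\tfrac{\alpha_\infty}2+\tan^2\tfrac\pi m\Big),
\end{equation}
where $\alpha_\infty$ is real, $\alpha_\infty(0)=0$ and $\alpha_\infty'>0$. In particular $\xi'>0$ on $(0,\ell_0]$.

Let $\sigma=(a,b)$ be a pair of coprime integers with $|\sigma|$ large, and set $v_L=\ell$. The filling equation at $C$ is
\begin{equation}\label{fill}
v_C=\frac{2\pi\ii}{b+af_C(\ell^2,v_C^2)}\ .
\end{equation}
The denominator is comparable to $|\sigma|$, because $f_C$ is close to $\ii/2$. By the contraction principle, (\ref{fill}) has a unique small solution $v_C=O(|\sigma|^{-1})$, and it depends smoothly on $\ell$.

\begin{defi}
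The wedge $W_\sigma(\ell)$ is obtained from this structure by filling $K$ and $C$, cutting along $F$ and completing. Its shift $s_\sigma(\ell)$ and its angle $\alpha_\sigma(\ell)$ are defined by $u_L=s_\sigma(\ell)+\ii\alpha_\sigma(\ell)$.
\end{defi}

A wedge is a compact hyperbolic orbifold with two totally geodesic faces, which meet at angle $\alpha_\sigma(\ell)$ along a closed geodesic of length $\ell$. Each face is a hyperbolic disc with two cone points of order $m$ and geodesic boundary of length $\ell$. Like a pair of pants, it is determined up to isotopy by these data. In particular \emph{the faces do not depend on $\sigma$}.

\begin{prop}\label{shift}
As $|\sigma|\to\infty$, uniformly for $\ell$ in compact subsets of $(0,\ell_0]$,
\[
\alpha_\sigma=\alpha_\infty+O(|\sigma|^{-2}),\qquad s_\sigma=-\frac{2\pi^2ab\,\xi'}{(b^2+a^2\xi)^2}+O(|\sigma|^{-4})\ .
\]
\end{prop}
\begin{proof}
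By (\ref{xi}) and (\ref{fill}), $v_C^2=-4\pi^2(b+\ii a\sqrt\xi)^{-2}+O(|\sigma|^{-4})$. Hence
\[
\mathrm{Im}(v_C^2)=\frac{8\pi^2ab\sqrt\xi}{(b^2+a^2\xi)^2}+O(|\sigma|^{-4})\ .
\]
By (\ref{sym}) and (\ref{xi}), $\ell\,\partial_2f_L(\ell^2,0)=\frac12\frac d{d\ell}\big(\ii\sqrt\xi\big)=\ii\xi'/(4\sqrt\xi)$. Therefore
\[
u_L=\ii\alpha_\infty+\frac{\ii\xi'}{4\sqrt\xi}\,v_C^2+O(|\sigma|^{-4})\ ,
\]
and we take real and imaginary parts.
\end{proof}

\section{Gluing the wedges}\label{sec:gluing}

Fix an integer $k\geq3$ with $2\pi/k<\alpha_\infty(\ell_0)$. Define $\ell_*$ by
\[
k\,\alpha_\infty(\ell_*)=2\pi\ ,
\]
and let $I\subset(0,\ell_0)$ be a compact interval containing $\ell_*$ in its interior.

Let $\Sigma$ be the $k$-fold cyclic cover of $S^3$ branched along $L$. We still write $L$ and $K$ for the preimages of these curves. The disc $F$ lifts to $k$ discs $F_1,\dots,F_k$ with common boundary $L$, the \emph{walls}. The region between $F_{j-1}$ and $F_j$ contains one lift $C_j$ of $C$. Given coprime pairs $\boldsymbol\sigma=(\sigma_1,\dots,\sigma_k)$, let $O(\boldsymbol\sigma)$ be the closed orbifold obtained from $\Sigma$ by surgery on each $C_j$ along $\sigma_j$, with singular locus $K$ of order $m$.

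Linking number with $K$ in $S^3$, taken modulo $m$, vanishes on the peripheral tori of $L$ and $C$. It therefore defines an $m$-fold cyclic cover $M(\boldsymbol\sigma)\to O(\boldsymbol\sigma)$ that is a closed manifold. A tube around $L$ lifts to $m$ disjoint copies.

\begin{lemma}\label{hypM}
The manifolds $M(\boldsymbol\sigma)$ are Dehn fillings of a cusped hyperbolic manifold $Y$ that depends only on $k$ and $m$. They are hyperbolic when all $|\sigma_j|$ are large, and they take infinitely many topological types along any sequence with $\min_j|\sigma_j|\to\infty$.
\end{lemma}
\begin{proof}
The structure of Lemma \ref{lambert} with $\alpha=2\pi/k$ and $\beta=2\pi/m$ lifts to a complete hyperbolic orbifold structure on $\Sigma\setminus\bigcup C_j$. Let $Y$ be its $m$-fold cover. By Thurston's Dehn filling theorem (\cite{Thu}), long fillings of $Y$ are hyperbolic, and the lengths of their core geodesics tend to zero.
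\end{proof}

From now on all $|\sigma_j|$ are large and $\ell\in I$. Normalise the wedges $W_{\sigma_j}(\ell)$ by isotopies so that they induce the same metric on $F$, and glue them cyclically by the identity of $F$. This gives a hyperbolic metric $h_\ell$ on $O(\boldsymbol\sigma)\setminus L$ with totally geodesic walls. The meridian of $L$ in $\Sigma$ is the concatenation of the meridians of the $k$ wedges. These develop to screw motions around the same axis, so their complex lengths add. Hence near $L$ the metric $h_\ell$ has the form (\ref{tube}), with $s$ and $\alpha$ replaced by
\[
s(\ell)=\sum_{j=1}^ks_{\sigma_j}(\ell)\qquad\text{and}\qquad A(\ell)=\sum_{j=1}^k\alpha_{\sigma_j}(\ell)\ .
\]
The construction is smooth in $\ell$, so after isotopies we may take the coordinates $(r,x,y)$ independent of $\ell$. As $|\sigma|\to\infty$, the wedges converge smoothly near their faces to those of Lemma \ref{lambert}. So the radius $r_0$ can be taken independent of $\boldsymbol\sigma$ too.

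When $s(\ell)=0$, the completion of $h_\ell$ is a cone metric on $O(\boldsymbol\sigma)$ with angle $A(\ell)$ along $L$. To compare two such cone metrics we replace every $h_\ell$ by a smooth metric. Choose a smooth function $\chi:[0,r_0)\to[0,1]$ equal to $0$ near $0$ and to $1$ on $[r_0/2,r_0)$. Let $\bar h_\ell$ be equal to $h_\ell$ outside the tube $\{r<r_0\}$, and inside it to
\[
dr^2+\sinh^2r\,\big(2\pi+\chi(r)(A(\ell)-2\pi)\big)^2dx^2+\cosh^2r\,\big(\ell\,dy+\chi(r)s(\ell)\,dx\big)^2\ .
\]
This is smooth and hyperbolic near $L$. We use the same name for its lift to $M(\boldsymbol\sigma)$.

\begin{prop}\label{variation}
If $s(\ell_1)=s(\ell_2)=0$, then on $M(\boldsymbol\sigma)$
\[
\cs(\bar h_{\ell_1},\bar h_{\ell_2})=\pm\frac m{2\pi^2}\int_{\ell_1}^{\ell_2}s(\ell)\,d\ell\ ,
\]
where the sign depends only on the orientation.
\end{prop}
\begin{proof}
We use the path $\bar h_\ell$ in (\ref{defcs}), and a dot denotes $d/d\ell$. Choose $r_1<r_2<r_0$ with $\chi=0$ near $[0,r_1]$ and $\chi=1$ near $[r_2,r_0)$. By Lemma \ref{vanish}(a), only the $m$ copies of the shell $\{r_1\leq r\leq r_2\}$ contribute. Let $\Gamma$ be the connection form in the frame $(\partial_r,\partial_x,\partial_y)$. Then
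\[
\tr(\mathbf R\wedge\mathbf R)=d\Xi,\qquad\Xi=\tr\big(\Gamma\wedge d\Gamma+\tfrac23\Gamma\wedge\Gamma\wedge\Gamma\big)\ ,
\]
and we apply Stokes' theorem on $[\ell_1,\ell_2]\times[r_1,r_2]\times(\R/\Z)^2$.

On the faces $\ell=\ell_1$, $\ell=\ell_2$ and $r=r_1$, the map $y\mapsto-y$ preserves the metrics and changes the frame by a constant matrix. It therefore preserves $\Xi$ and reverses the orientation, so these faces contribute nothing.

On the face $r=r_2$ we have $\Xi=\tr(\Gamma_y\dot\Gamma_x-\Gamma_x\dot\Gamma_y)\,d\ell\wedge dx\wedge dy$. Let $T$ and $\II$ be the shape operator and the second fundamental form of the torus. For coordinate fields $U,V$ tangent to it, $\Gamma_U\partial_r=TU$ and $\Gamma_UV=-\II(U,V)\partial_r$. Hence
\[
\tr(\Gamma_V\dot\Gamma_U)=-\II(V,\dot TU)-\dot{\II}(U,TV)\ .
\]
Differentiating the identity $\II(U,TV)=\II(V,TU)$, we get
\[
\tr(\Gamma_V\dot\Gamma_U-\Gamma_U\dot\Gamma_V)=2\,\II(U,\dot TV)-2\,\II(V,\dot TU)\ .
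\]
Put $c=\sinh r_2\cosh r_2$. From (\ref{tube}),
\[
T\partial_y=\tanh r_2\,\partial_y,\qquad T\partial_x=\coth r_2\,\partial_x-\frac s{c\,\ell}\,\partial_y,\qquad\II(\partial_y,\partial_y)=c\,\ell^2\ .
\]
So $\tr(\Gamma_y\dot\Gamma_x-\Gamma_x\dot\Gamma_y)=2\ell^2\frac d{d\ell}(s/\ell)=2(\ell\dot s-s)$. Since $s$ vanishes at $\ell_1$ and $\ell_2$, the integral of this function is $-4\int s\,d\ell$. Multiplying by $m/8\pi^2$ gives the result.
\end{proof}

\section{Folding}\label{sec:folding}

We now realise the cone metrics on piecewise totally geodesic hypersurfaces, and smooth these without changing the invariant.

\begin{prop}\label{fold}
For every $\epsilon>0$ there is $\epsilon'>0$, depending also on $k$ and $m$, with the following property. Suppose that $|\ell-\ell_*|<\epsilon'$, that all $|\sigma_j|>1/\epsilon'$, and that
\[
s(\ell)=0,\qquad\kappa\,\big(2\pi-A(\ell)\big)>0\ .
\]
Then $M(\boldsymbol\sigma)$ carries embedding data $(g,B)$ in $Q_\kappa$ whose principal curvatures lie in $(-\epsilon,\epsilon)$ and such that $\cs(\bar h_\ell,g)=0$.
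\end{prop}
\begin{proof}
We construct the data on $O=O(\boldsymbol\sigma)$ and then lift them. Write $\alpha_j=\alpha_{\sigma_j}(\ell)$. These angles tend to $2\pi/k$ as $\epsilon'\to0$. Split $\R^5=\R^{1,1}\oplus V$, where $V=\C\oplus\R$ has the form $|\zeta|^2+\kappa t^2$.

\smallskip
\emph{Step 1: a polyhedral cone.} For $\rho$ close to $1$ define $\phi_j\in(0,\pi)$ by $\rho\sin(\phi_j/2)=\sin(\alpha_j/2)$. The sum $\sum\phi_j$ equals $A(\ell)$ at $\rho=1$, and its derivative in $\rho$ is negative and bounded away from zero. So there is $\rho$ with $\sum\phi_j=2\pi$. It satisfies $\kappa(1-\rho^2)>0$ and tends to $1$ as $\epsilon'\to0$. The vectors
\[
c_j=\Big(\rho\,e^{\ii(\phi_1+\dots+\phi_j)},\ \sqrt{\kappa(1-\rho^2)}\Big)\in V,\qquad j\in\Z/k,
\]
satisfy $\langle c_j,c_j\rangle=1$ and $\langle c_{j-1},c_j\rangle=1-2\rho^2\sin^2(\phi_j/2)=\cos\alpha_j$. Consecutive vectors thus span Euclidean sectors of angles $\alpha_j$. Their union is the graph $P$ of a piecewise linear function $\varphi:\C\to\R$, whose Lipschitz constant tends to $0$ with $\epsilon'$.

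\smallskip
\emph{Step 2: local models.} Let $e(z)=(\cosh z,\sinh z)\in\R^{1,1}$. The hypersurface
\begin{equation}\label{modeltube}
\Big\{\sqrt{1+\langle w,w\rangle}\;e(z)+w\ :\ z\in\R,\ w\in P\Big\}\subset Q_\kappa
\end{equation}
consists of $k$ totally geodesic sectors of angles $\alpha_j$ around a geodesic. Since $s(\ell)=0$, its quotient by $z\mapsto z+\ell$ is an isometric model for the tube around $L$ with the metric $h_\ell$. The wall $F_j$ corresponds to the ray through $c_j$.

Let $V_j$ be the orthogonal complement of $c_j$ in $V$, and let $H_j\cong\HH^2$ be the hyperboloid of $\R^{1,1}\oplus\R c_j$. Near the ray through $c_j$ the cone $P$ coincides with $\R c_j\times\beta_j$, where $\beta_j\subset V_j$ is a broken line with corner at the origin. The hypersurface
\begin{equation}\label{modelwall}
\Big\{\sqrt{1+\langle w,w\rangle}\;p+w\ :\ p\in H_j,\ w\in\beta_j\Big\}\subset Q_\kappa
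\end{equation}
is a copy of $\HH^3$ folded along $H_j$. It is invariant under the isometries of $H_j$, acting trivially on $V_j$. It is therefore an isometric model for a collar of $F_j$, including at the cone points. The wall $F_j$ has only one boundary component, and near it the two models agree, since both are the intersection of $Q_\kappa$ with $\R^{1,1}\times\R c_j\times\beta_j$.

\smallskip
\emph{Step 3: smoothing.} Let $P'$ be the graph of the convolution of $\varphi$ with a smooth radial kernel of mass one, supported in a disc of radius $\delta$. Choose $\delta$ small enough that:
\begin{itemize}
\item a disc of radius $\delta$ centred in $\{|\zeta|\geq r_0/4\}$ meets at most one of the rays along which $\varphi$ is not smooth;
\item the parts of the walls outside the tube of radius $r_0/4$ have disjoint embedded collars of width $3\delta$.
\end{itemize}
As $\epsilon'\to0$, the geometry near the walls converges to that of the fixed orbifold in Lemma \ref{hypM}. So $\delta$ can be chosen independently of $\epsilon'$.

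Convolution commutes with translations and preserves linear functions. Hence, over $\{|\zeta|\geq r_0/4\}$, the surface $P'$ equals $P$ away from the rays, and near the ray through $c_j$ it equals $\R c_j\times\beta_j'$. Here $\beta'_j\subset V_j$ is a smooth curve that agrees with $\beta_j$ outside the $2\delta$-neighbourhood of the corner.

Replace $P$ by $P'$ in (\ref{modeltube}), on the tube $\{r<r_0\}$. Replace $\beta_j$ by $\beta_j'$ in (\ref{modelwall}), on the collars outside $\{r\leq r_0/2\}$. Elsewhere keep the hyperbolic metric, with $B=0$. The new models agree on their overlaps, for the same reason as before.

As $\epsilon'\to0$ with $\delta$ fixed, the convolution tends to $0$ with all its derivatives on compact sets. The new models then converge smoothly to the totally geodesic hypersurface $\{x_4=0\}$. The convergence is uniform, because the models are homogeneous in $z$ and in $p$. So for small $\epsilon'$ they are spacelike and have principal curvatures in $(-\epsilon,\epsilon)$. Using the normal close to $\partial_{x_4}$, we obtain embedding data $(g,B)$.

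\smallskip
\emph{Step 4: the invariant.} We identify the smoothed hypersurface with $O$ as follows. Outside the tube and the collars we use the identity. On the collar of $F_j$ we use $(p,w)\mapsto(p,\vartheta_j(w))$, where $\vartheta_j:\beta'_j\to\beta_j$ is a diffeomorphism for the arclength parameters and is the identity away from the corner. On the outer part of the tube the resulting map preserves $z$ and commutes with the translations in $z$. It is thus the product of an embedding of an annulus with the identity in $z$. We extend that embedding over the disc.

Consider the path $(1-t)\bar h_\ell+tg$. Outside the tube and the collars it is constant. On the tube, both metrics are invariant under all reflections $z\mapsto2z_0-z$; for $\bar h_\ell$ this holds because $s(\ell)=0$ and $z=\ell y$. On the collars outside $\{r\leq r_0/2\}$ we have $\bar h_\ell=h_\ell$, and both metrics are invariant under the local reflections of the wall, acting on the variable $p$. Every point of the tube or of the collars is fixed by one of these maps, and they reverse orientation. By Lemma \ref{vanish}(b), the integrand of (\ref{defcs}) vanishes everywhere.
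\end{proof}

\begin{oss}
For $\kappa=-1$ the hypersurface of Step 2 is convex, and its faces are the convex hulls of their limit sets. It is thus a boundary component of the convex core, as in \cite{MST}, and the construction prescribes the cone metric $h_\ell$ on it. This fact is not used below.
\end{oss}

\section{Proof of the main result}\label{sec:proof}

It remains to choose the slopes so that $s$ has many zeros, at which its primitive takes different values.

\begin{prop}\label{many}
Let $N\geq2$, let $k\geq3N$ be as in Section \ref{sec:gluing}, and let $\kappa=\pm1$ and $\epsilon>0$. There is a sequence $\boldsymbol\sigma^n$ with $\min_j|\sigma_j^n|\to\infty$ such that, for large $n$, the manifold $M(\boldsymbol\sigma^n)$ carries embedding data $(g_1,B_1),\dots,(g_N,B_N)$ in $Q_\kappa$ with principal curvatures in $(-\epsilon,\epsilon)$ and
\[
0<|\cs(g_i,g_{i'})|<\tfrac12\qquad\text{for }i\neq i'\ .
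\]
\end{prop}
\begin{proof}
Take $\epsilon'$ from Proposition \ref{fold}, small enough that $(\ell_*-\epsilon',\ell_*+\epsilon')\subset I$. Let $I'=(\ell_*,\ell_*+\epsilon')$ if $\kappa=-1$, and $I'=(\ell_*-\epsilon',\ell_*)$ if $\kappa=1$. On $I'$ we have $\kappa(2\pi-k\alpha_\infty)>0$.

For $\gamma\in\R^k$ consider the function
\[
\Psi(\ell)=\sum_{j=1}^k\frac{\gamma_j}{j^2+\xi(\ell)}\ .
\]
These functions are exactly the quotients $q(\xi)/\prod_j(j^2+\xi)$, with $q$ a polynomial of degree less than $k$. Since $\xi'>0$ and $k\geq3N$, Hermite interpolation allows us to prescribe the $2$-jets of $\Psi$ at any $N$ points of $I'$. So we can choose $\gamma$ such that $\Psi$ has nondegenerate critical points $\ell_1,\dots,\ell_N\in I'$ with distinct critical values. This condition is open, so we may also assume that no $\gamma_j$ is zero.

Define the coprime pairs $\sigma_j^n=(a_j^n,b_j^n)$ by
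\[
a_j^n=\Big\lfloor n\sqrt{2\pi^2j/|\gamma_j|}\Big\rfloor,\qquad b_j^n=\mathrm{sign}(\gamma_j)\,j\,a_j^n+1\ .
\]
Let $s_n$ and $A_n$ be the total shift and the total angle for $\boldsymbol\sigma^n$. By Proposition \ref{shift}, uniformly on $I$,
\[
n^2s_n\longrightarrow-\sum_{j=1}^k\frac{\gamma_j\,\xi'}{(j^2+\xi)^2}=\Psi',\qquad A_n\longrightarrow k\alpha_\infty\ .
\]
The function $\Psi'$ changes sign at each $\ell_i$, so $s_n$ has zeros $\ell_{i,n}\to\ell_i$. For large $n$, Proposition \ref{fold} applies at each of them and gives data $(g_i,B_i)$ on $M(\boldsymbol\sigma^n)$. By Propositions \ref{fold} and \ref{variation},
\[
\cs(g_i,g_{i'})=\pm\frac m{2\pi^2}\int_{\ell_{i,n}}^{\ell_{i',n}}s_n\,d\ell=\pm\frac m{2\pi^2n^2}\big(\Psi(\ell_{i'})-\Psi(\ell_i)+o(1)\big)\ .
\]
For $i\neq i'$ and $n$ large, this is nonzero and smaller than $\frac12$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
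Fix $k\geq3N$ as above and let $Y$ be given by Lemma \ref{hypM}. Apply Proposition \ref{many} with $\kappa=-1$. By Lemma \ref{hypM}, the manifolds $M=M(\boldsymbol\sigma^n)$ include infinitely many closed hyperbolic fillings of $Y$. Let $X_i$ be the GHMC spacetime with data $(g_i,B_i)$. Then (i) holds by construction.

In a finite cover, the numbers $\cs(g_i,g_{i'})$ are multiplied by the degree, so they remain nonzero. The lifts of the $X_i$ therefore have distinct $\eta$-invariants, and Proposition \ref{locconst} gives (ii). Since $\cs(g_i,g_{i'})\notin\frac12\Z$, Proposition \ref{rigid} gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{exotic}]
Let $h$ be the hyperbolic metric of $M$. At least $N-1$ of the metrics $g_i$ satisfy $\cs(h,g_i)\neq0$, and this persists in every finite cover $\hat M$. A Fuchsian spacetime in $\GH(\hat M)$ has the $\eta$-invariant of the lift of $h$, so we conclude by Proposition \ref{locconst}.
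\end{proof}

\begin{proof}[Proof of Corollary \ref{boundary}]
By Proposition \ref{locconst}, $\eta(g_+)=\eta(g_-)$, and this value is a continuous function of the pair with discrete image. It remains to show that it takes at least $N$ values.

We may assume $\epsilon<1$. Each eigenvalue of $B_i$ is then $\tan\theta$ with $|\theta|<\pi/4$. The metric (\ref{adsmetric}) is nondegenerate for $|t|\leq\pi/4$, and the corresponding principal curvature of the slice at time $t$ is $\tan(\theta-t)$. This is negative at $t=\pi/4$ and positive at $t=-\pi/4$. Hence $M\times[-\pi/4,\pi/4]$ is a compact convex AdS manifold in $X_i$, and its boundary metrics have invariant $\eta(X_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyperbolic}]
Apply Proposition \ref{many} with $\kappa=1$ and $\epsilon<1$. The metric
\[
dt^2+g_i\big((\cosh t\,\Id+\sinh t\,B_i)\,\cdot\,,(\cosh t\,\Id+\sinh t\,B_i)\,\cdot\,\big)
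\]
is nondegenerate, hyperbolic and complete on $M\times\R$. For large $t_0$ the compact domain $M\times[-t_0,t_0]$ is convex, so the metric is convex cocompact. Its holonomy is that of $(g_i,B_i)$. By Proposition \ref{rigid} these $N$ holonomies lie in distinct components of $\Hom(\pi_1M,GL(5,\C))$, hence of $\Hom(\pi_1M,SO_0(4,1))$.
\end{proof}

\begin{thebibliography}{BDLM}

\bibitem[Ada]{Ada} C. Adams, \emph{Thrice-punctured spheres in hyperbolic 3-manifolds}, Trans. Amer. Math. Soc. 287 (1985).

\bibitem[ABBZ]{ABBZ} L. Andersson, T. Barbot, F. B\'eguin, A. Zeghib, \emph{Cosmological time versus CMC time in spacetimes of constant curvature}, Asian J. Math. 16 (2012).

\bibitem[Apa]{Apa} B. Apanasov, \emph{Non-standard uniformized conformal structures on hyperbolic manifolds}, Invent. Math. 105 (1991).

\bibitem[APS]{APS} M. Atiyah, V. Patodi, I. Singer, \emph{Spectral asymmetry and Riemannian geometry I}, Math. Proc. Cambridge Philos. Soc. 77 (1975).

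\bibitem[BDLM]{BDLM} S. Ballas, J. Danciger, G.-S. Lee, L. Marquis, \emph{Exotic real projective Dehn surgery space}, work announced in lectures.

\bibitem[Bar]{Bar} T. Barbot, \emph{Deformations of Fuchsian AdS representations are quasi-Fuchsian}, J. Differential Geom. 101 (2015).

\bibitem[BBD+]{BBD} T. Barbot, F. Bonsante, J. Danciger, W. Goldman, F. Gu\'eritaud, F. Kassel, K. Krasnov, J.-M. Schlenker, A. Zeghib, \emph{Some open questions on anti-de Sitter geometry}, arXiv:1205.6103.

\bibitem[BM]{BM} T. Barbot, Q. M\'erigot, \emph{Anosov AdS representations are quasi-Fuchsian}, Groups Geom. Dyn. 6 (2012).

\bibitem[BS]{BS} A. Bernal, M. S\'anchez, \emph{Further results on the smoothability of Cauchy hypersurfaces and Cauchy time functions}, Lett. Math. Phys. 77 (2006).

\bibitem[BK]{BK} J. Beyrer, F. Kassel, \emph{$\HH^{p,q}$-convex cocompactness and higher higher Teichm\"uller spaces}, arXiv:2305.15031.

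\bibitem[BP]{BP} M. Boileau, J. Porti, \emph{Geometrization of 3-orbifolds of cyclic type}, Ast\'erisque 272 (2001).

\bibitem[Bon]{Bon} F. Bonsante, \emph{Flat spacetimes with compact hyperbolic Cauchy surfaces}, J. Differential Geom. 69 (2005).

\bibitem[CS]{CS} S.-S. Chern, J. Simons, \emph{Characteristic forms and geometric invariants}, Ann. of Math. 99 (1974).

\bibitem[CBG]{CBG} Y. Choquet-Bruhat, R. Geroch, \emph{Global aspects of the Cauchy problem in general relativity}, Comm. Math. Phys. 14 (1969).

\bibitem[GT]{GT} M. Gromov, W. Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987).

\bibitem[KK]{KK} P. Kirk, E. Klassen, \emph{Chern--Simons invariants of 3-manifolds and representation spaces of knot groups}, Math. Ann. 287 (1990).

\bibitem[LM]{LM} G.-S. Lee, L. Marquis, \emph{Anti-de Sitter strictly GHC-regular groups which are not lattices}, Trans. Amer. Math. Soc. 372 (2019).

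\bibitem[Mes]{Mess} G. Mess, \emph{Lorentz spacetimes of constant curvature}, Geom. Dedicata 126 (2007).

\bibitem[MST]{MST} D. Monclair, J.-M. Schlenker, N. Tholozan, \emph{Gromov--Thurston manifolds and anti-de Sitter geometry}, arXiv:2310.12003.

\bibitem[NZ]{NZ} W. Neumann, D. Zagier, \emph{Volumes of hyperbolic three-manifolds}, Topology 24 (1985).

\bibitem[PSS]{PSS} R. Prosanov, J.-M. Schlenker, G. A. Smith, \emph{On $(2,1)$-dimensional anti-de Sitter spacetimes with convex boundary}, arXiv:2610.05506.

\bibitem[Tam]{Tam} A. Tamburelli, \emph{Prescribing metrics on the boundary of Anti-de Sitter 3-manifolds}, arXiv:1604.05186.

\bibitem[Thu]{Thu} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1980.

\bibitem[Yos]{Yos} T. Yoshida, \emph{The $\eta$-invariant of hyperbolic 3-manifolds}, Invent. Math. 81 (1985).

\end{thebibliography}

\end{document}
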